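\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Ricci flow and the sphere theorem on cone manifolds]
{Singular Ricci Flow and the Differentiable Sphere Theorem on Cone Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Ricci flow with bounded curvature on compact spaces of any dimension $n\ge3$ with polyhedral cone singularities of arbitrary depth and cone angles at most $\pi$. The flow is unique and keeps the cone angles. It preserves every curvature condition covered by Hamilton's maximum principle, in particular positivity of the curvature operator. We then prove the convergence theorems of Hamilton, B\"ohm--Wilking, Brendle--Schoen and Brendle for these spaces. For every angle between $\pi$ and $2\pi$ the existence theorem fails. The results follow from a theorem on incomplete manifolds of finite volume, in which essential self-adjointness of a Dirac operator takes the place of completeness.
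\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

On a closed Riemannian manifold $(M,g)$, one solves the Ricci flow equation
\begin{equation}\label{RF}
\p_t g(t)=-2\Ric(g(t)),\qquad g(0)=g,
\end{equation}
by passing to the parabolic Ricci de Turck flow. Its geometric applications come from the maximum principle for the curvature tensor, which in a moving frame satisfies
\begin{equation}\label{Rm-eq}
\p_t\Rm=\Delta \Rm+Q(\Rm).
\end{equation}
Here $\Delta=-\n^*\n$, and $Q$ is Hamilton's quadratic map \cite{Ham86}.

Both steps are in doubt when $M$ is the regular part of a singular space. The de Turck vector field need not integrate to diffeomorphisms, and the available curvature estimates degenerate at the singular set. Kr\"oncke, Marxen and Vertman \cite{KMV} showed that, for certain isolated conical singularities, bounded Ricci curvature and positive scalar curvature survive nevertheless. They proposed positivity of the curvature operator as the next problem. A metric with bounded Ricci curvature and nonnegative curvature operator has bounded curvature. The problem therefore concerns singularities with flat tangent cones, and these are typically not isolated.

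We solve it for \emph{cone metrics}, whose singularities are modelled on arbitrary Euclidean polyhedral cones, see Definition \ref{cone-metric}. Throughout, $M$ is connected of dimension $n\ge 3$, and $I$ is the curvature tensor of the unit sphere. A set of algebraic curvature tensors is called \emph{invariant} if it is closed, convex, $O(n)$-invariant and preserved by the ODE $\dot R=Q(R)$.

\begin{thm}\label{main1}
Let $g$ be a cone metric with bounded curvature and cone angles at most $\pi$.
\begin{enumerate}
\item There is a unique maximal solution of \eqref{RF} on $M\times[0,T)$ whose curvature is bounded on compact time intervals. One has $T\ge c(n)/\sup|\Rm(g)|$, and if $T<\infty$ the curvature is unbounded as $t\to T$.
\item If $\Rm(g)$ takes values in an invariant set, so does $\Rm(g(t))$. In particular, the condition $\Rm\ge\ve I$ on the curvature operator is preserved for every $\ve\ge0$.
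\item Each $g(t)$ is a cone metric with the same cone angles as $g$.
\end{enumerate}
\end{thm}

We call $g$ \emph{uniformly PIC1} if, for some $\ve>0$, the trivial extension of $\Rm-\ve I$ to $TM\oplus\R$ has nonnegative isotropic curvature. For $n=3$ this means that $\Ric$ is uniformly positive. For all $n$ it holds if the curvature operator is uniformly positive, or if the sectional curvatures lie in a compact subinterval of $(1,4)$.

\begin{thm}\label{main2}
If in addition $g$ is uniformly PIC1, then $T<\infty$. As $t\to T$, the metrics $g(t)/(2(n-1)(T-t))$ converge uniformly on $M$, and smoothly on compact subsets, to a metric of constant sectional curvature $1$. The limit is a cone metric with the same cone angles as $g$.
\end{thm}

The geometry of the singular set enters through a single analytic property. Let $D=d+d^*$ be the Hodge Dirac operator on forms with values in $\Lambda T^*M$. We call a possibly incomplete manifold $(M,g)$ \emph{admissible} if it has finite volume and bounded curvature, and $D$ is essentially self-adjoint on $C_c^\infty$.

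\begin{thm}\label{main3}
Statements (1) and (2) of Theorem \ref{main1}, and the convergence in Theorem \ref{main2}, hold on every admissible manifold. The metrics $g(t)$ are again admissible.
\end{thm}

This theorem assumes no stratification, no asymptotic expansion and no bound on derivatives of the curvature. Finally, the bound on the angles is sharp.

\begin{thm}\label{main4}
For every $\alpha\in(\pi,2\pi)$ there are cone metrics on $S^n$, with angle $\alpha$ along $S^{n-2}$ and with $\sup|\Rm-I|$ arbitrarily small, from which no Ricci flow with bounded curvature starts.
\end{thm}

Flows that keep a conical singularity were constructed on surfaces by Yin \cite{Yin} and by Mazzeo, Rubinstein and Sesum \cite{MRS}, and in the K\"ahler setting by Chen and Wang \cite{CW}. In these cases the equation is scalar. In general dimension, Vertman \cite{Ver} constructed a Ricci de Turck flow for a smooth edge under a spectral condition, and Kr\"oncke and Vertman \cite{KV} studied stability for isolated cones. These works allow non-flat Ricci-flat cones, which we do not treat. Marxen and Vertman \cite{MV} obtained a Ricci de Turck flow on every incomplete manifold of bounded curvature, without a uniform curvature bound at positive times. On closed manifolds, Theorem \ref{main2} is due to Hamilton \cite{Ham82,Ham86}, B\"ohm and Wilking \cite{BW}, Brendle and Schoen \cite{BS} and Brendle \cite{Br}. Orbifolds are included in \cite{BW}. We use the pinching sets of these authors as they stand.

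One may instead let the flow smooth the singularities, as in the work of Lebedeva, Matveev, Petrunin and Shevchishin \cite{LMPS}, Gianniotis and Schulze \cite{GS} and Lavoyer \cite{Lav}. Those flows lose the singular set and its angles.

Our construction does not use the de Turck gauge. We treat the curvature tensor as an independent unknown $R$ which solves \eqref{Rm-eq}, so that it is bounded from the outset. We then prove that $R$ satisfies the second Bianchi identity and is the curvature of the evolving metric. Essential self-adjointness is what prevents a violation of that identity from entering through the singular set. Propagating constraints in this way is familiar from general relativity, see Friedrich and Nagy \cite{FN}. Our energy arguments adapt those of Kotschwar \cite{Kot}. The link between angles at most $\pi$ and essential self-adjointness was found by Weiss \cite{Wei} for three-dimensional cone manifolds of constant curvature.

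\section{Geometric preliminaries on cone manifolds}

A \emph{polyhedral cone} $\cC$ is a space obtained from finitely many $n$-dimensional Euclidean simplicial cones by gluing their facets isometrically in pairs. We assume that it is connected off the apex, and subdivide it so that its faces form a simplicial complex. Let $\cC^{(j)}$ be the $j$-skeleton. Let $\Sigma\subset\cC^{(n-2)}$ be a subcomplex outside of which $\cC$ is a flat manifold, with metric $g_\cC$, and put $r=d(\cdot,\Sigma)$. The \emph{cone angles} are those total angles around $(n-2)$-faces that differ from $2\pi$.

We need two elementary facts. Both hold because the barycentric coordinates are Lipschitz functions on $\cC$.

\smallskip
(P1) Put $d_j=d(\cdot,\cC^{(j)})$ and $d_{-1}=\infty$. There is $c\in(0,1)$ such that, for $y$ in an open $j$-face, $B(y,c\,d_{j-1}(y))$ is a ball about the apex of the tangent cone $\cC_y=\R^j\times\cC'$. We call such a ball \emph{conical}. Given $x$, remove from $(0,\infty)$ the $n$ intervals $[\frac c4d_j(x),4d_j(x)]$, $0\le j<n$. On each remaining interval of radii $s$ there is a fixed $y$ such that $d(x,y)\le s/4$ and $B(y,2s)$ is conical. Indeed, take a nearest point of $\cC^{(j)}$, with $j$ minimal such that $s>4d_j(x)$. In particular, $B(x,c'r(x))$ is a Euclidean ball for some $c'>0$.

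\smallskip
(P2) On each simplicial cone, $r$ is at least a constant times the distance to the $(n-2)$-faces of that cone. For $0<\g<1$, the function $|z|^{2\g-2}$ on $\R^2$ lies in $L^p+L^\infty$ for some $p>1$. Working on each simplicial cone, we obtain for every $\ve>0$
\begin{equation}\label{hardy}
\int_{B(x,s)}r^{2\g-2}\le Cs^{n-2+2\g},\qquad \|r^{\g-1}v\|\le\ve\|\n v\|+C_\ve\|v\| .
\end{equation}
Here and below, $\|\cdot\|$ is the $L^2$ norm.

\begin{defn}\label{cone-metric}
A smooth metric $g$ on $M$ is a \emph{cone metric} if its completion $X$ is compact and $X\setminus M$ is covered by finitely many charts of the following kind. A chart is a homeomorphism from a ball $U$ about the apex of a polyhedral cone onto an open subset of $X$. It maps $U\setminus\Sigma$ diffeomorphically onto the part of that subset lying in $M$, and for some $N$ and $\g\in(0,1)$
\begin{equation}\label{cone-def}
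N^{-1}g_\cC\le g\le Ng_\cC,\qquad |\n^{\cC}g|\le Nr^{\g-1}.
\end{equation}
The cone angles of $g$ are those of the model cones.
\end{defn}

Examples are cone manifolds of constant curvature, Riemannian orbifolds without mirrors, and edge metrics with constant angle along a submanifold of codimension two. After shrinking the charts slightly, $r$ is comparable to the distance from $X\setminus M$, which we also denote by $r$. A metric $g'$ that is uniformly equivalent to $g$ and satisfies $|\n^gg'|\le Cr^{\g'-1}$ for some $\g'>0$ is then a cone metric with the same angles.

\begin{lem}\label{tangent}
For each $y\in U$ there is a parallel metric $g_y$ on the regular part of $\cC_y$ with $|g-g_y|\le Cd(y,\cdot)^\g$ near $y$. The space $(\cC_y,g_y)$ is a polyhedral cone with the same cone angles as $\cC_y$.
\end{lem}

\begin{proof}
On each simplicial cone, the gradients of the components of $g$ are bounded by $C\,\mathrm{dist}(\cdot,\text{boundary})^{\g-1}$. So the components are $\g$-H\"older up to the boundary. Their values at $y$ match across facets and define $g_y$. All metrics $(1-s)g_\cC+sg_y$ have the same connection, hence the same holonomy around an $(n-2)$-face. The cosine of the total angle is therefore independent of $s$, and by continuity so is the angle.
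\end{proof}

\section{Sobolev spaces and the maximum principle}

For a bundle with a metric connection, $H^1$ is the space of sections $v$ with $v,\n v\in L^2$, and $H^1_0$ is the closure of $C_c^\infty$ in $H^1$. We write $L^2H^1$ and $L^2L^2$ for the corresponding spaces of sections that are square integrable in time.

We call $(M,g)$ \emph{parabolic} if it has finite volume and $1\in H_0^1$. There are then compactly supported Lipschitz functions $0\le\chi_k\le1$ that tend to $1$ in $H^1$ and almost everywhere. Every $v\in H^1$ is the $H^1$-limit of compactly supported sections $v_j$ with $|v_j|\le|v|$, namely $v_j=\chi_{k(j)}\min(1,j/|v|)\,v$ for $k(j)$ large. Cone metrics are parabolic, by the logarithmic cutoff in codimension two.

In this section $g(t)$, $t\in[t_0,t_1]$, is a smooth family of parabolic metrics with $|\p_tg|$ bounded, and $w\in L^2H^1$ is a smooth section over $M\times[t_0,t_1]$.

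\begin{lem}\label{cutoff}
There are compactly supported Lipschitz functions $0\le\eta_j\le1$ on $M$ such that $\eta_j\to1$ almost everywhere and $\iint(1+|w|^2)|\n\eta_j|^2\to0$.
\end{lem}

\begin{proof}
The function $\bar w=(1+\int|w|^2dt)^{1/2}$ lies in $H^1$. Let $\zeta$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $\eta_j=\chi_k\,\zeta(\bar w/j)$. Then
\[
\bar w|\n\eta_j|\le C|\n\bar w|\,1_{\{\bar w\ge j\}}+2j|\n\chi_k| .
\]
Choose $k=k(j)$ large.
\end{proof}

\begin{lem}\label{max}
Let $G$ be locally Lipschitz, with $|G|\le C(1+|w|^2)$ and $|\n G|\le C(1+|w|)(1+|\n w|)$. Suppose that $(\p_t-\Delta)G\le C_0G$ weakly on $\{G>0\}$. Then
\[
\int G_+(t)\le e^{C'(t-t_0)}\int G_+(t_0),
\]
where $C'$ depends only on $n$, $C_0$ and $\sup|\p_tg|$.
\end{lem}

\begin{proof}
The function $G_+$ is a weak subsolution, so $\frac d{dt}\int\eta_jG_+\le C'\int\eta_jG_++\int|\n\eta_j||\n G|$. By Lemma \ref{cutoff}, the time integral of the last term tends to zero.
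\end{proof}

\section{Hodge Dirac operator and admissibility}

A \emph{double form} is a section of $\Lambda T^*M\otimes\Lambda T^*M$, complexified when convenient. The operators $d$ and $d^*$, and Clifford multiplication $e\cdot=e\wedge-\,i_e$, act on the first factor. Thus $D=\sum e_j\cdot\n_j$ and $D^2=-\Delta+\Rm\,*$, where $*$ denotes a universal bilinear contraction. If $|\Rm|\le K$, then
\begin{equation}\label{bochner}
\big|\,\|\n\omega\|^2-\|D\omega\|^2\big|\le C(n)K\|\omega\|^2\qquad(\omega\in H^1_0).
\end{equation}
So for bounded curvature, essential self-adjointness means that
\begin{equation}\label{gaffney}
\omega,\,D\omega\in L^2\quad\Longrightarrow\quad\omega\in H^1_0 .
\end{equation}
This property can be checked locally, using a finite Lipschitz partition of unity. Taking $\omega=1$ shows that admissible manifolds are parabolic.

\begin{lem}\label{perturb}
There is $\ve_n>0$ with the following property. Let $g$ have bounded curvature and let its operator $D$ be essentially self-adjoint. Suppose that $|g'-g|\le\ve_n$, and that $\|v\n g'\|\le\ve_n\|\n v\|+C\|v\|$ for all $v\in C_c^\infty(M)$. Then the operator $D'$ of $g'$ is essentially self-adjoint.
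\end{lem}

\begin{proof}
Identify the two $L^2$ spaces by means of $(g^{-1}g')^{1/2}$ and the square root of the ratio of the volume forms. Then $|(D'-D)\omega|\le C(n)(\ve_n|\n\omega|+|\n g'||\omega|)$. By \eqref{bochner}, this symmetric perturbation has relative bound less than one, and the Kato--Rellich theorem applies.
\end{proof}

The next proof is an induction over strata that uses the spectrum of the link, as in \cite{Wei} and \cite{WXY}.

\begin{thm}\label{admissible}
A cone metric with bounded curvature and cone angles at most $\pi$ is admissible.
\end{thm}

\begin{proof}
It suffices to prove \eqref{gaffney} for flat polyhedral cones. Indeed, near a singular point $y$, the metric $g$ agrees with $g_y+\zeta(g-g_y)$, where $\zeta$ is a radial cutoff function of small support. By Lemma \ref{tangent} and \eqref{hardy}, Lemma \ref{perturb} applies to this perturbation of $g_y$. Multiplying approximating sequences by a cutoff function keeps them inside the chart.

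We prove \eqref{gaffney} on $\cC\setminus\cC^{(k-2)}$ by induction on $k=\dim\cC\ge2$. It then also holds on the larger set $\cC\setminus\Sigma$.

Let $\rho$ be the distance from the apex and $\nu=\p_\rho$. Trivialize the bundles by radial parallel transport. For an orthonormal frame $e_j$ of the link, put $c_j=\nu\cdot e_j\cdot$, $\n_j'=\n_j-\frac12c_j$ and $A=\sum c_j\n_j'$. Then
\begin{equation}\label{polar}
D=\nu\cdot\Big(\p_\rho+\frac{k-1}{2\rho}-\frac A\rho\Big).
\end{equation}
Locally, the double forms are a sum of flat spinor bundles, and $A$ is a sum of spin Dirac operators of the unit sphere. In particular $A$ is symmetric and anticommutes with $\nu\cdot$. The Lichnerowicz formula gives
\begin{equation}\label{lich}
A^2=\n'^*\n'+\tfrac14(k-1)(k-2).
\end{equation}

\emph{The case $k=2$.} The link is a circle of length $\alpha$, with $\alpha\le\pi$ or $\alpha=2\pi$. Over a closed link, \eqref{polar} is essentially self-adjoint if $A$ has no eigenvalue $\lambda\in(-\frac12,\frac12)$, see \cite{Chou,BrS}. Suppose that $A\phi=\lambda\phi$ for such a $\lambda$. Applying $\nu\cdot$ if necessary, we may assume that $\phi$ has even degree in the first factor. The bundle $\Lambda^{\rm even}$ is trivial, and the second factor is a sum of flat line bundles with holonomy $e^{ij\alpha}$, $j\in\{0,\pm1\}$. The section $\rho^{\lambda-1/2}\phi$ is harmonic, so
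\[
|\lambda-\tfrac12|=|j+2\pi l/\alpha|\quad\text{for some }l\in\mathbb Z .
\]
The left side lies in $(0,1)$, while the right side is $0$ or at least $1$. This is a contradiction.

\emph{Products.} If \eqref{gaffney} holds on $\cC'$, it holds on $\R^l\times\cC'$. To see this, take the Fourier transform in $\R^l$ of an $L^2$ solution of $D\omega=\pm i\omega$. At each frequency, $D$ becomes a bounded symmetric perturbation of a sum of copies of $D_{\cC'}$. Hence $\omega=0$.

\emph{The case $k\ge3$.} Let $\omega,D\omega\in L^2$. We may assume that $\omega$ has bounded support. By induction and the product case, $\omega$ is locally in $H_0^1$ away from the apex. For $\psi=\rho^{-(k-1)/2}\phi\in C_c^\infty$ and $s=\log\rho$, formulas \eqref{polar} and \eqref{lich} give
\[
\int\rho|D\psi|^2=\iint\big(|\p_s\phi|^2+|A\phi|^2\big)\,ds\ge\frac12\int\rho^{-1}|\psi|^2 .
\]
Apply this to $\psi=f\omega$ with $f=\rho^{1/2}/(\rho+\ve)$. This is allowed, since cutting off at $\rho\sim\delta$ produces an error of at most $C\ve^{-1}\|\omega\|_{L^2(\rho<2\delta)}$, which tends to zero with $\delta$. As $\rho|f'|\le f/2$, we get
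\[
\big(\tfrac1{\sqrt2}-\tfrac12\big)\|(\rho+\ve)^{-1}\omega\|\le\|D\omega\| .
\]
Thus $\omega/\rho\in L^2$. The forms obtained by cutting off $\omega$ near the apex therefore converge to $\omega$ in the graph norm of $D$.
\end{proof}

\section{Existence and uniqueness of singular Ricci flow}

In this section $(M,g_0)$ is parabolic and $|\Rm(g_0)|\le1$. The time $T>0$ is smaller than a constant depending only on $n$.

\subsection{The relaxed system}

Let $V=(TM,g_0)$, with connection $\n^0$. The unknowns are an isomorphism $\iota(t):V\to TM$ and an algebraic curvature tensor $R(t)$ on $V$, with Ricci contraction $\Rc_{ik}=R_{ijkj}$. Let $g(t)$ be the metric for which $\iota(t)$ is an isometry. We use $\iota$ to transfer all tensors to $V$. The Levi-Civita connection of $g(t)$ becomes a metric connection $\n=\n^0+a$ on $V$, and the curvature tensor of $g(t)$ is denoted by $F$. The operators $\Delta,d,d^*,D$ and the measure $\mu_t$ are those of $g(t)$. The \emph{relaxed system} is
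\begin{equation}\label{relaxed}
\p_t\iota=\iota\circ\Rc,\qquad\p_tR=\Delta R+Q(R),\qquad \iota(0)=\id,\quad R(0)=R_0 .
\end{equation}
It implies $\p_tg=-2\Rc$. Ricci flows are exactly the solutions with $R=F$.

The variation formula for the connection, and a contraction of $dR$, give
\begin{equation}\label{dta}
\langle(\p_ta)(\iota e_p)e_j,e_i\rangle=\n_i\Rc_{jp}-\n_j\Rc_{ip}=(dR)_{ijk,pk}-(d^*R)_{p,ij}.
\end{equation}
So $\p_ta=L_t(DR)$, where the bundle map $L_t$ is a smooth function of $\iota(t)$. It is essential that $DR$, and not all of $\n R$, appears here.

We first consider the linear equation $\p_tS=\Delta S+q$, for given $\iota$ with $\iota^{-1}\p_t\iota$ bounded, and with bounded data $q$ and $S_0$. Solve it on an exhaustion of $M$ by smooth compact domains $\Omega$, with $S_\Omega=S_0$ on the parabolic boundary. In the limit we obtain a solution with
\begin{equation}\label{linear}
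|S|\le\sup|S_0|+t\sup|q| .
\end{equation}
It is the only bounded solution. Indeed, a difference $S$ of two of them satisfies $\frac d{dt}\int\chi_k^2|S|^2\le C\int\chi_k^2|S|^2+C\|\n\chi_k\|^2$.

\begin{prop}\label{solve}
For smooth $R_0$ with $|R_0|\le1$, the system \eqref{relaxed} has a smooth solution on $M\times[0,T]$ with $|R|\le2$. If $R_0$ ranges over a bounded subset of $C^\infty_{\rm loc}$, the solutions can be chosen in a bounded subset of $C^\infty_{\rm loc}(M\times[0,T])$.
\end{prop}

\begin{proof}
Choose a $\frac12$-Lipschitz function $\sigma:M\to(0,\sqrt T]$, smaller than half the injectivity radius, such that
\[
\sigma^j|(\n^0)^j\Rm(g_0)|+\sigma^j|(\n^0)^jR_0|\le A_j\quad\text{for all }j,\qquad A_j=2\ \text{ for }j\le6 .
\]
To do so, impose the bound $2$ for $j\le6+l$ outside the $l$-th set of a compact exhaustion, and pass to a Lipschitz minorant. One $\sigma$ serves for a bounded family of $R_0$.

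Let $[S]_{k,t}$ be the supremum of the $C^{1/2,1/4}$ norms of the spatial derivatives of $S$ of order at most $k$. The supremum is taken over all cylinders $B(x,\sigma(x))\times([s-\sigma(x)^2,s]\cap[0,t])$, each rescaled to unit size. For constants to be chosen, with $\lambda_2=0$, let $\mathcal K$ be the set of curvature tensors $R'$ on $M\times[0,T]$ with
\[
|R'|\le2,\qquad[R']_{k,t}\le\Lambda_ke^{\lambda_kt}\quad(k\ge2,\ t\le T).
\]
This is a compact convex subset of $C^0_{\rm loc}$. Given $R'\in\mathcal K$, define $\iota$ by the first equation in \eqref{relaxed} with $R'$ in place of $R$. Let $R$ be the bounded solution of $\p_tR=\Delta R+Q(R')$ with $R(0)=R_0$. By \eqref{linear}, $|R|\le2$.

The operator $\Delta$ has scalar principal part. Its coefficients of order $2-j$ involve at most $j$ derivatives of $\iota$. By the Cauchy--Schwarz inequality in time,
\[
[\iota-\id]_{k,t}^2\le C\int_0^t[\iota\circ\Rc']^2_{k,s}\,ds .
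\]
If $T$ is small in terms of $\Lambda_2$, Gronwall's lemma shows that $[\iota-\id]_{2,T}$ is small. The interior Schauder estimates, up to the initial time, then give $[R]_{2,T}\le C(n)(1+T\Lambda_2)$. We take $\Lambda_2=2C(n)$ and then $T\le1/\Lambda_2$.

For $k\ge3$ we differentiate the equation $k-2$ times. The $k$-th derivatives of $\iota$ occur linearly, so
\[
[R]_{k,t}\le C_k(1+[\iota]_{k,t})\le C_k'\big(1+\Lambda_ke^{\lambda_kt}/\sqrt{\lambda_k}\big).
\]
Here $C'_k$ depends on the $A_j$ and on the constants already chosen, but not on $\Lambda_k$ or $\lambda_k$. Taking $\Lambda_k=2C_k'$ and $\lambda_k=\Lambda_k^2$, we get $R\in\mathcal K$. The map $R'\mapsto R$ is continuous, by uniqueness of bounded solutions. The Schauder--Tychonoff theorem gives a fixed point, and the equations show that it is smooth in time as well.
\end{proof}

From now on, $(\iota,R)$ is any smooth solution of \eqref{relaxed} with $|R|\le2$. We put $\beta=|\n R|+|a|+|\n^0\iota|$.

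\begin{lem}\label{cacc}
For every function $v\in H^1(M)$,
\begin{equation}\label{mult}
\|\beta v\|_{L^2L^2}\le C\|v\|_{H^1},\qquad\big\|(|a|+|\n^0\iota|)(t)\,v\big\|\le C\sqrt t\,\|v\|_{H^1},
\end{equation}
with $C=C(n)$. In particular $R\in L^2H^1$, and $\n$ and $\n^0$ define equivalent $H^1$ norms. If $R_0\in H^1$, then $\p_tR\in L^2L^2$.
\end{lem}

\begin{proof}
We have $(\p_t-\Delta)|R|^2\le-2|\n R|^2+C$. Multiply by $v^2$, with $v\in C_c^\infty$, and integrate by parts. This gives $\iint v^2|\n R|^2\le C\|v\|^2_{H^1}$, which extends to $v\in H^1$ by density. By \eqref{dta}, \eqref{relaxed} and Gronwall's lemma, $|a|+|\n^0\iota|\le C\int_0^t|\n R|\,ds$ pointwise. This proves \eqref{mult}.

The tensor $R$ is the limit of the solutions $S=S_\Omega$ with $q=Q(R)$ and $S_0=R_0$. Since $\p_tS=0$ on $\p\Omega$ and $|\p_ta|\le C|\n R|$,
\[
\frac d{dt}\int_\Omega|\n S|^2+\int_\Omega|\p_tS|^2\le C\int_\Omega\big(1+|\n S|^2+|\n R|^2\big).
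\]
If $R_0\in H^1$, this bounds $\p_tS$ in $L^2L^2$ independently of $\Omega$.
\end{proof}

\subsection{Regularity of $DR$}

The following is the main step. We cannot simply apply \eqref{gaffney} to $DR$, because $D^2R$ contains the term $F*R$, and $F$ is not yet known to be integrable.

\begin{prop}\label{key}
If $g_0$ is admissible and $R_0\in H^1$, then $u:=DR\in L^2H^1$.
\end{prop}

\begin{proof}
In this proof the contractions $*$ may have coefficients that are smooth functions of $\iota$. Let $P_t=\sum e_j\cdot\n^0_{\iota e_j}$, so that $D=P_t+a\,*$. Since $D$ is symmetric with respect to $\mu_t$, the formal $\mu_t$-adjoint of $P_t$ has the form $P_t^*=P_t+a\,*$.

By admissibility and \eqref{bochner}, the operators $P_0\pm i:H^1\to L^2$ have inverses bounded by $C(n)$. By \eqref{mult}, $P_t$ and $P_t^*$ differ from $P_0$ by at most $C\sqrt T$ as operators $H^1\to L^2$. Hence
\[
P_t-i,\ \ P_t^*+i:\ H^1\to L^2
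\]
are isomorphisms with uniformly bounded inverses. The first of them is Lipschitz in $t$.

The curvature of $\n^0+a$ is $\Rm(g_0)+d^{\n^0}a+a\wedge a$. So the identity $Du=-\Delta R+F*R$ takes the form
\begin{equation}\label{volterra}
(P_t^*+i)u=f+\mathcal M_ta,\qquad\p_ta=L_tu,\qquad a(0)=0 .
\end{equation}
Here $f=Q(R)-\p_tR+iu+\Rm(g_0)*R$ lies in $L^2L^2$ by Lemma \ref{cacc}, and $\mathcal M_t$ is the linear operator
\[
\mathcal M_tb=\n^0b*R+b*a*R+b*u .
\]
We regard \eqref{volterra} as a linear system with given coefficients. We shall construct a regular solution, and then show that it coincides with $(u,a)$.

\emph{Existence of a regular solution.} Let $\mathcal H$ be the space of $b$ with $b(0)=0$ and $\|b\|_{\mathcal H}:=\|\p_tb\|_{L^2H^1}<\infty$. For $b\in\mathcal H$ we have $|b(t)|\le\bar b:=\int_0^T|\p_sb|\,ds$, and $\|\bar b\|_{H^1}\le\sqrt T\|b\|_{\mathcal H}$. By \eqref{mult},
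\[
\|\mathcal Mb\|_{L^2L^2}\le C\|\n^0b\|_{L^2L^2}+C\|\beta\bar b\|_{L^2L^2}\le C\sqrt T\|b\|_{\mathcal H}.
\]
Also by \eqref{mult}, the maps $L_t$ are uniformly bounded on $H^1$. So
\[
b\mapsto\int_0^tL_s(P_s^*+i)^{-1}(f+\mathcal M_sb)\,ds
\]
is a contraction of $\mathcal H$. Its fixed point $\hat a$, together with $\hat u=(P^*+i)^{-1}(f+\mathcal M\hat a)\in L^2H^1$, solves \eqref{volterra}.

\emph{Uniqueness in $L^2$.} Put $b=a-\hat a\in L^\infty L^2$ and $w=u-\hat u\in L^2L^2$. Then $\p_tb=L_tw$ and $(P_t^*+i)w=\mathcal M_tb$. Test the second equation with a compactly supported $v\in H^1$, and integrate the term $\n^0b*R$ by parts. For almost every $s$ this gives
\begin{equation}\label{weak}
\big|(w(s),(P_s-i)v)_{\mu_s}\big|\le C\|b(s)\|\big(\|v\|_{H^1}+\|\beta(s)v\|\big).
\end{equation}
The inequality extends to all $v\in H^1$, by approximation with $|v_j|\le|v|$.

Given $\phi\in L^2$, set
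\[
v(s)=(P_s-i)^{-1}\Big(\frac{d\mu_0}{d\mu_s}L_s^*\phi\Big).
\]
This is a Lipschitz curve in $H^1$, with $\|v\|_{H^1}+\|\p_sv\|_{H^1}\le C\|\phi\|$. Hence $|v(s)|\le\bar v:=|v(0)|+\int_0^T|\p_sv|\,ds$, where $\|\bar v\|_{H^1}\le C\|\phi\|$. By \eqref{weak} and \eqref{mult},
\[
|(b(t),\phi)_{\mu_0}|=\Big|\int_0^t\big(w(s),(P_s-i)v(s)\big)_{\mu_s}ds\Big|\le C\sqrt T\,\sup_s\|b(s)\|\,\|\phi\| .
\]
For small $T$ this forces $b=0$. Since $P_s-i$ is onto, \eqref{weak} now gives $w=0$.
\end{proof}

\subsection{Propagation of the constraints}

Put $E=R-F$ and $B=dR$.

\begin{prop}\label{constraint}
If $B\in L^2H^1$, then $\|E(t)\|^2+\|B(t)\|^2\le C(n)(\|E(0)\|^2+\|B(0)\|^2)$.
\end{prop}

\begin{proof}
We first derive a closed system. The variation formula for the curvature is
\[
\p_tF_{ijkl}=\n_i(\n_k\Rc_{lj}-\n_l\Rc_{kj})-\n_j(\n_k\Rc_{li}-\n_l\Rc_{ki})+F*R .
\]
By \eqref{dta}, this equals $-dd^*R+F*R$ plus contractions of $\n B$. On the other hand, $\p_tR=-dd^*R-d^*B+F*R+Q(R)$. Commuting $\n$ with $\p_t-\Delta$ gives
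\[
(\p_t-\Delta)\n R=R*\n R+F*\n R+\n F*R .
\]
Substituting $F=R-E$, we find
\begin{align*}
\p_tE&=\ell(\n B)+E*R+\mathcal Q(R),\\
(\p_t-\Delta)B&=\dv(E*R)+E*\n R+\mathcal B(R,\n R),
\end{align*}
where $\ell$, $\mathcal Q$ and $\mathcal B$ are universal linear, quadratic and bilinear maps.

On a Ricci flow of a closed manifold, $E$ and $B$ vanish identically. Every pair $(R,\n R)$ with $dR=0$ occurs at a point of some closed manifold. Hence $\mathcal Q=0$, and $\mathcal B(R,\n R)$ vanishes whenever $B=0$, which means that $\mathcal B(R,\n R)=R*B$. Therefore
\begin{equation}\label{system}
\begin{gathered}
|\p_tE|\le C(|\n B|+|E|),\qquad(\p_t-\Delta)B=\dv Y+Z,\\
|Y|\le C|E|,\qquad|Z|\le C(|E||\n R|+|B|).
\end{gathered}
\end{equation}

The coefficient $|\n R|$ may be unbounded. We absorb it with the weight $\Phi=64+|R|^2$, which satisfies $(\p_t-\Delta)\Phi\le-2|\n R|^2+C$ and $|\n\Phi|\le4|\n R|$. For a cutoff function $\eta$, let $J=\int\eta^2(\Phi|B|^2+|E|^2)\,d\mu_t$ and $W=|B||\n R|+|\n B|$. Integration by parts gives
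\begin{align*}
J'\le{}&\int\eta^2\big(-2|B|^2|\n R|^2-128|\n B|^2+16|B||\n R||\n B|\big)\\
&+C\int\big(\eta^2|E|W+\eta|\n\eta||B|(W+|E|)\big)+CJ .
\end{align*}
The first integrand is at most $-\frac12\eta^2W^2$. Thus $J'\le CJ+C\int|\n\eta|^2|B|^2$. Apply Gronwall's lemma, and use the cutoff functions of Lemma \ref{cutoff} for $w=B$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{thm}\label{existence}
If $g_0$ is admissible and $|\Rm(g_0)|\le1$, there is a Ricci flow on $M\times[0,c(n)]$ that starts at $g_0$, satisfies $|\Rm|\le2$, and consists of admissible metrics.
\end{thm}

\begin{proof}
Let $F_0=\Rm(g_0)$. Using the Friedrichs Laplacian of $g_0$, set
\[
R^\ve=(1-\ve\Delta)^{-1}F_0=\int_0^\infty e^{-s}e^{\ve s\Delta}F_0\,ds .
\]
This is an algebraic curvature tensor in $H^1$ with $|R^\ve|\le1$. It tends to $F_0$ in $L^2$, and in $C^\infty_{\rm loc}$ by interior estimates for the heat equation. Moreover $\ve\|\n R^\ve\|^2=(F_0-R^\ve,R^\ve)\to0$.

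We claim that $B^\ve=dR^\ve\to0$ in $L^2$. Since $D^2R^\ve\in L^2$, both $B^\ve$ and $d^*R^\ve$ lie in $H_0^1$ by \eqref{gaffney}. Using $dF_0=0$, we get
\[
\|B^\ve\|^2=(R^\ve-F_0,d^*B^\ve)=-\ve\,(d^*B^\ve+dd^*R^\ve+F_0*R^\ve,\,d^*B^\ve).
\]
As $d^*d^*$ is a bounded curvature term, $|(dd^*R^\ve,d^*B^\ve)|\le C\|\n R^\ve\|^2$. So $\|B^\ve\|^2\le C\ve(\|\n R^\ve\|^2+\operatorname{vol}M)\to0$, as claimed.

Solve \eqref{relaxed} with initial value $R^\ve$. By Propositions \ref{key} and \ref{constraint}, $\sup_t\|E(t)\|\to0$ as $\ve\to0$. By Proposition \ref{solve}, a subsequence of the solutions converges in $C^\infty_{\rm loc}$. The limit has $R=F$, so it is a Ricci flow. Its metrics are admissible by \eqref{mult} and Lemma \ref{perturb}.
\end{proof}

\begin{thm}\label{unique}
Two Ricci flows with bounded curvature and the same parabolic initial metric coincide.
\end{thm}

\begin{proof}
For two such flows $g$ and $\tilde g$, put $h=g-\tilde g$, $A=\n-\tilde\n$, $S=\Rm-\widetilde{\Rm}$ and $q=|\tilde\n\widetilde\Rm|_{\tilde g}$. The tensors $h$ and $S$ are bounded. Subtracting the evolution equations, as in \cite{Kot}, gives
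\begin{gather*}
|\p_th|\le C|S|,\qquad|\n h|\le C|A|,\qquad|\p_tA|\le C(|\n S|+|A|+q|h|),\\
(\p_t-\Delta)S=\dv Y+Z,\quad|Y|\le C(q|h|+|A|),\quad|Z|\le C(q|A|+|h|+|S|).
\end{gather*}
The weight $\Phi=\Lambda+|\widetilde\Rm|^2_{\tilde g}$ satisfies $|\n\Phi|\le Cq$ and
\[
\p_t\Phi\le\n_i(\tilde g^{ij}\p_j\Phi)+Cq|A|-2q^2+C .
\]
Let $J=\int\eta^2(\Phi|S|^2+N\Phi|h|^2+|A|^2)\,d\mu_t$, and write $(x_1,x_2,x_3)=(q|S|,|\n S|,q|h|)$. After integration by parts, the terms in $J'$ that are quadratic in the $x_i$ are at most $\eta^2$ times
\[
-2x_1^2-2\Lambda x_2^2-2Nx_3^2+C(x_1x_2+x_1x_3+\Lambda x_2x_3).
\]
This form is negative definite if first $\Lambda$ and then $N$ is large. All other terms are bounded by $Cy\,(y+\eta\sum x_i)$, where $y=\eta(|S|+|h|+|A|)+|\n\eta|$. Hence $J'\le CJ+C\|\n\eta\|^2$. Take $\eta=\chi_k$ and let $k\to\infty$.
\end{proof}

Rescaling and restarting the flow, we obtain statement (1) of Theorem \ref{main1} for every admissible metric, with all $g(t)$ admissible.

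\section{Regularity of curvature along the singular Ricci flow}

Let $g(t)$ be the flow of an admissible metric. Write $\kappa=\mathrm{scal}/(n(n-1))$, $\Ro=\Rm-\kappa I$ and $u=D\Rm=d^*\Rm$. Since $n\ge3$, the contracted Bianchi identities give
\[
|\n\kappa|\le C|u|,\qquad|\n\Rm|\le C|\n\Ro| .
\]
One has $Q(\kappa I+\Ro)=2(n-1)\kappa^2I+2(n-2)\kappa\Ro'+Q(\Ro)$, where $\Ro'$ is the trace-free Ricci component of $\Ro$, see \cite[\S2]{BW}. Hence
\begin{equation}\label{Ro}
(\p_t-\Delta)|\Ro|^2\le-2|\n\Ro|^2+\big(4(n-2)|\kappa|+C|\Ro|\big)|\Ro|^2 .
\end{equation}

\subsection{A global derivative estimate}

Shi's local estimates \cite{Shi} for $\n\Rm$ degenerate at the singular set. The divergence of the curvature, however, obeys a uniform bound.

\begin{lem}\label{shi}
If $|\Rm|\le K$ on $M\times[t_0,t_1]$ and $K(t_1-t_0)\le1$, then
\[
|u(t_1)|\le C(n)(t_1-t_0)^{-1/2}\sup_{M\times[t_0,t_1]}|\Ro| .
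\]
\end{lem}

\begin{proof}
By Lemma \ref{cacc}, $\Rm(t)\in H^1$ for almost every $t$. Increasing $t_0$ by an arbitrarily small amount, we may assume this at $t_0$. The same lemma gives $\Delta\Rm\in L^2L^2$. So $Du\in L^2L^2$, and $u\in L^2H^1$ by \eqref{gaffney} and \eqref{bochner}.

Since $(\p_t-\Delta)u=\Rm*\n\Rm$, inequality \eqref{Ro} gives, for large $\Lambda=\Lambda(n)$,
\[
(\p_t-\Delta)\big((t-t_0)|u|^2+\Lambda|\Ro|^2\big)\le CK\sup|\Ro|^2 .
\]
Now apply Lemma \ref{max} with $w=(u,\Rm)$.
\end{proof}

\subsection{Preservation of the cone structure}

\begin{lem}\label{morrey}
Equip a polyhedral cone $\cC$ with a parallel metric that is $\Lambda$-equivalent to $g_\cC$. There are $\ve_0,\g_0\in(0,1)$, depending only on $\cC$ and $\Lambda$, with the following property. Let $0<\g<\g_0$. Let $\omega$ be an $H^1$ double form on the ball $B_{2s_0}$ about the apex, with $|D\omega|\le\ve_0|\n\omega|+Nr^{\g-1}$. Then
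\[
\int_{B(x,s)}|\n\omega|^2\le C\big(N^2+\|\n\omega\|^2\big)s^{n-2+2\g}\qquad(x\in B_{s_0},\ s\le s_0).
\]
\end{lem}

\begin{proof}
Consider first an $H^1$ harmonic double form $\omega'$ on a conical ball. The connection Laplacian of the link has discrete spectrum, by Rellich's theorem on each simplex. Separation of variables writes $\omega'$ as a parallel form plus homogeneous terms of degree at least some $\g_0>0$. By the min-max principle, $\g_0$ can be chosen uniformly for the finitely many tangent cones and all the metrics in question. The terms are orthogonal for the Dirichlet energy on concentric balls, so this energy decays with exponent $n-2+2\g_0$.

Apply this on each of the intervals of radii in (P1). The omitted intervals have bounded ratio, so for any $x$ and any $\omega'$ harmonic on $B(x,s)$,
\[
\int_{B(x,\theta s)}|\n\omega'|^2\le C\theta^{n-2+2\g_0}\int_{B(x,s)}|\n\omega'|^2\qquad(0<\theta<1).
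\]

Now write $\omega=\omega'+\psi$ on $B(x,s)$, with $\omega'$ harmonic and $\psi\in H_0^1(B(x,s))$. Since the metric is flat, $\|\n\psi\|^2=(\n\omega,\n\psi)=(D\omega,D\psi)$ and $\|D\psi\|=\|\n\psi\|$. Hence $\|\n\psi\|\le\|D\omega\|_{L^2(B(x,s))}$. By \eqref{hardy}, the function $\Theta(s)=\int_{B(x,s)}|\n\omega|^2$ satisfies
\[
\Theta(\theta s)\le C(\theta^{n-2+2\g_0}+\ve_0^2)\Theta(s)+CN^2s^{n-2+2\g}.
\]
Fix $\theta$ and then $\ve_0$ so that the first coefficient is at most $\theta^{n-2+\g_0}$, and iterate. This proves the claim with $\g_0/2$ in place of $\g_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} (3)]
Fix $T_1<T$. On $[0,T_1]$ the curvature is bounded and the metrics are uniformly equivalent. Suppose that $g(t_0)$ satisfies \eqref{cone-def} in the original charts. We show that this persists for a time that does not depend on $t_0\in[0,T_1]$.

The constants $\ve_0,\g_0$ of Lemma \ref{morrey} can be chosen uniformly for all tangent cones $(\cC_y,g_y)$ of all such $g(t_0)$. We may assume $\g<\g_0$. By Lemma \ref{tangent}, we can cover the singular set by finitely many balls $B_{s_0}$ in these cones, with $|g(t_0)-g_y|\le\ve$ on $B_{2s_0}$. Start $\iota$ and $a$ at time $t_0$. Use $\iota$ and $(g_y^{-1}g(t_0))^{1/2}$ to transfer $\Rm(t)$ to a double form $\omega$ on the flat cone. In terms of the flat operators,
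\begin{equation}\label{flatD}
|D\omega|\le C(n)(\ve+|\iota-\id|)|\n\omega|+C|u|+C(r^{\g-1}+|a|)|\omega| .
\end{equation}
By Lemma \ref{shi}, $|u|\le C(t-t_0)^{-1/2}$. So $a$ is bounded by \eqref{dta}, and $\|\n\omega\|\le C(t-t_0)^{-1/2}$ by \eqref{gaffney} and \eqref{bochner}. If $\ve$ and $t-t_0$ are small in terms of $\ve_0$ and the curvature bound, Lemma \ref{morrey} gives
\[
\int_{B(x,s)}|\n\Rm(t)|^2\le C(t-t_0)^{-1}s^{n-2+2\g}
\]
near the singular set.

We have $(\p_t-\Delta)|\n\Rm|^2\le C|\n\Rm|^2$. Where $r^2\le t-t_0$, apply Moser's mean value inequality on a Euclidean cylinder of radius comparable to $r$. Elsewhere, and away from the singular set, use Shi's local estimate. Together these give
\[
|\n\Rm|\le C(t-t_0)^{-1/2}r^{\g-1}.
\]
Integrating $\p_t\n^{g(t_0)}g=-2\n^{g(t_0)}\Ric$ yields $|\n^{g(t_0)}g(t)|\le Cr^{\g-1}$. So \eqref{cone-def} holds for $g(t)$, and finitely many steps reach $T_1$.
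\end{proof}

\section{Positivity of curvature along the singular Ricci flow}

\subsection{Invariant curvature conditions}

\begin{proof}[Proof of Theorem \ref{main1} (2) for admissible metrics]
Let $\mathcal F$ be invariant, and let $\Pi$ be the nearest point projection onto it. The function $|R-\Pi R|^2$ is convex and $C^{1,1}$, with gradient $2(R-\Pi R)$. Invariance gives $\langle R-\Pi R,Q(\Pi R)\rangle\le0$. Hence $G=|\Rm-\Pi\Rm|^2$ satisfies, weakly,
\[
(\p_t-\Delta)G\le2\langle\Rm-\Pi\Rm,\,Q(\Rm)-Q(\Pi\Rm)\rangle\le CG .
\]
Since $\Rm\in L^2H^1$, Lemma \ref{max} gives $G=0$.
\end{proof}

\subsection{A local Myers theorem}

Minimizing geodesics need not stay in $M$, so we use the heat flow to bound the diameter. The first inequality in the proof is that of Bakry and Ledoux \cite{BL}.

\begin{lem}\label{myers}
Let $(M,g)$ be admissible with $\Ric\ge0$, and put $\ell=\sqrt{2n}$. If $\Ric\ge1$ on $B(x,200\ell)$, then $M=B(x,4\ell)$.
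\end{lem}

\begin{proof}
Let $L=200\ell$, $f=\min(d(x,\cdot),L)\in H^1$ and $f_t=e^{t\Delta}f\ge0$. For $t>0$, both $\Delta f_t$ and $df_t$ lie in $H^1$, the latter by \eqref{gaffney}. As $t\to0$, the spectral theorem gives $df_t\to df$ and $\sqrt t\,\Delta f_t\to0$ in $L^2$. We may therefore apply Lemma \ref{max} on $[t_0,1]$ and let $t_0\to0$.

By Bochner's formula, $|\n f_t|^2+\frac{2t}n(\Delta f_t)^2$ is a subsolution of the heat equation. So it is at most $1$, and consequently $|f_t-f|\le\ell$ for $t\le1$. Outside $B(x,L)$ we then have $f_t\ge L/2$. Hence on all of $M$
\[
(\p_t-\Delta)|\n f_t|^2\le-2|\n f_t|^2+4f_t/L .
\]
Lemma \ref{max} gives $|\n f_1|^2\le e^{-2}+2f_1/L$. On $B(x,5\ell)$ this is less than $\frac15$. If there were a point $y$ with $d(x,y)=4\ell$, we would get $2\ell\le f_1(y)-f_1(x)\le4\ell/\sqrt5$, which is false.
\end{proof}

\subsection{Convergence to constant curvature}

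We use the following result on the ODE, due to Hamilton \cite{Ham86} for $n=3$ and to Brendle \cite{Br} for $n\ge4$; see also \cite{BrBook}. The cone of weakly PIC1 tensors is invariant, and its elements have $\Ric\ge0$. Every compact subset of its interior lies in an invariant set on which, for each $\ve>0$,
\begin{equation}\label{pinch}
|\Ro|\le\ve\kappa+C_\ve .
\end{equation}
With Lemmas \ref{shi} and \ref{myers} in hand, we can follow Hamilton's scheme as presented in \cite[Chapter 5]{BrBook}.

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main3}]
Let $g$ be admissible and uniformly PIC1. Then $\Ric\ge0$ and \eqref{pinch} hold along the flow. We have
\begin{equation}\label{kappa}
0\le(\p_t-\Delta)\kappa-2(n-1)\kappa^2\le C|\Ro|^2 .
\end{equation}
By Lemma \ref{max}, $\inf\kappa$ is positive and nondecreasing, and $T<\infty$. Thus $|\Rm|\le C\kappa$, and $\bar\kappa(t)=\sup_{M\times[0,t]}\kappa$ tends to infinity as $t\to T$.

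\emph{Step 1: the curvature becomes almost constant.} For $t$ near $T$, choose $x$ and $t'\le t$ with $\kappa(x,t')\ge\bar\kappa(t)-1$. Then $t'\to T$ as $t\to T$. By \eqref{pinch} and Lemma \ref{shi}, $\sup|\n\kappa(t')|=o(\bar\kappa(t)^{3/2})$. On the $g(t')$-ball about $x$ of radius $200\ell\,\bar\kappa(t)^{-1/2}$, we therefore have $\kappa\ge(1-o(1))\bar\kappa(t)$ and $\Ric\ge\bar\kappa(t)$. By Lemma \ref{myers}, this ball is all of $M$. Hence
\[
\inf\kappa(t)\ge\inf\kappa(t')\ge(1-o(1))\bar\kappa(t).
\]

\emph{Step 2: the rate.} Put $\kappa_*=1/(2(n-1)(T-t))$ and $\vartheta(t)=\sup_{M\times[t,T)}|\Ro|^2/\kappa^2$. By Step 1 and \eqref{pinch}, $\vartheta\to0$. The curvature blows up exactly at time $T$, so comparing \eqref{kappa} with the corresponding ODEs gives
\begin{equation}\label{ode}
\inf\kappa(t)\le\kappa_*(t)\le(1+C\vartheta(t))\sup\kappa(t).
\end{equation}
Thus $\kappa/\kappa_*\to1$ uniformly. Since $\frac{n-2}{n-1}<1-\frac1n$, inequality \eqref{Ro} gives, for $t$ near $T$,
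\[
(\p_t-\Delta)|\Ro|^2\le\frac{2-2/n}{T-t}|\Ro|^2 .
\]
Write $\theta=(T-t)^{1/n}$. Lemma \ref{max} gives $|\Ro|\le C\theta\kappa_*$, and Lemma \ref{shi} gives $|u|\le C\theta\kappa_*^{3/2}$. By Lemma \ref{myers} the diameter is at most $C\kappa_*^{-1/2}$, so the oscillation of $\kappa$ is at most $C\theta\kappa_*$. With \eqref{ode}, we conclude that $\hat g=\kappa_*g$ satisfies
\begin{equation}\label{decay}
|\Rm(\hat g)-I|+|D\Rm(\hat g)|\le C\theta .
\end{equation}

\emph{Step 3: the limit.} We have
\begin{equation}\label{normalized}
\p_t\hat g=-2\kappa_*\big(\Ric(\hat g)-(n-1)\hat g\big),\qquad\int_0^T\kappa_*\theta\,dt<\infty .
\end{equation}
So $\hat g$ converges uniformly to a metric $g_\infty$ that is uniformly equivalent to $g$. On compact subsets, Shi's local estimates bound all derivatives of $\Rm(\hat g)$. By interpolation with \eqref{decay}, these derivatives decay like a power of $T-t$. The convergence is therefore locally smooth, and $\Rm(g_\infty)=I$. This completes the proof of Theorem \ref{main3}.

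\emph{Step 4: the cone structure of the limit.} Let $g$ be a cone metric. We repeat the proof of Theorem \ref{main1} (3) for $\hat g$ on all of $[t_0,T)$, with $\omega$ the transfer of $\Rm(\hat g)-I$. By \eqref{normalized}, the rescaled $\iota$ stays as close to the identity as we wish if $t_0$ is near $T$. By \eqref{dta} and \eqref{decay}, $a$ stays bounded. So \eqref{flatD} gives $|D\omega|\le\ve_0|\n\omega|+C\theta r^{\g-1}$, and \eqref{bochner} gives $\|\n\omega\|\le C\theta$. Lemma \ref{morrey} and the mean value inequality yield $|\n\Rm(\hat g)|\le C\theta r^{\g-1}$ for $t$ near $T$. Differentiating \eqref{normalized} in space and integrating in time shows that $g_\infty$ satisfies \eqref{cone-def} in the original charts.
\end{proof}

\section*{Appendix: Sharpness of the angle condition}

\begin{proof}[Proof of Theorem \ref{main4}]
Let $m=2\pi/\alpha\in(1,2)$. For $0<r\le\pi/2$ and $\varphi\in\R/\alpha\mathbb Z$, consider
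\[
g=dr^2+\sin^2r\,d\varphi^2+(\cos^2r+\zeta(r)\phi)\,g_{S^{n-2}},\qquad\phi=\ve r^{m+2}\cos m\varphi .
\]
Here $\zeta$ equals $1$ near $0$ and vanishes for $r\ge1$. This is a cone metric on $S^n$ with angle $\alpha$, and $|\Rm-I|\le C\ve r^m$. Suppose that it has a Ricci flow with bounded curvature on a short time interval.

The tensor $Z=\Rm-(1-2(n-1)t)^{-1}I$ satisfies $dZ=0$ and $|(\p_t-\Delta)Z|\le C|Z|$. By Shi's local estimates, $|\n^{g(t)}-\n^{g}|\le C/r$. Hence $\Delta_{g(t)}\sin^2r\le\Lambda$ for some $\Lambda$, and $(\sin^2r+\Lambda t)^{m/2}$ is a supersolution of the heat equation. Lemmas \ref{cacc} and \ref{max} require only parabolicity, and they give
\[
|Z|\le C(r^2+t)^{m/2}.
\]

Dilate space by $\lambda^{-1}$ about a singular point, and time by $\lambda^{-2}$, and let $\lambda\to0$. By the local derivative estimates with bounds on the initial data \cite[Chapter 3]{MT}, the flows converge smoothly on compact subsets of $\{r>0\}\times[0,\infty)$. The limit is the static flat metric on $\cC_\alpha\times\R^{n-2}$, where $\cC_\alpha$ is the two-dimensional cone of angle $\alpha$.

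A subsequence of $\lambda^{-m}Z$ converges to a solution $Z_\infty$ of the heat equation, with $dZ_\infty=0$ and $|Z_\infty|\le C(r^2+t)^{m/2}$. Its initial value is the linearized curvature of $\phi\,g_{\R^{n-2}}$. Solutions with this growth are determined by their initial values, as one sees from the positive caloric barrier $|x|^2+2nt-\log r$. In particular, $Z_\infty$ is invariant under translations of $\R^{n-2}$.

Consider the Ricci contraction of $Z_\infty$. Let $S$ be the trace-free part of its restriction to $\cC_\alpha$, and let $\tau$ be its trace over $\R^{n-2}$. Both solve the heat equation, with
\[
S(0)=-\tfrac{n-2}2(\n^2\phi)^\circ,\qquad\tau(0)=-\tfrac{n-2}2\Delta\phi=-2(n-2)(m+1)\ve r^m\cos m\varphi .
\]
Since $\tau(0)$ is harmonic, $\tau$ does not depend on $t$. The contracted Bianchi identity reads $\dv S=\frac12d\tau$. So $S(t)-S(0)$ is trace-free and divergence-free on a flat surface, and is therefore harmonic. It follows that $\p_tS=\Delta S(0)=\n^2\tau(0)$, that is,
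\[
S(t)=S(0)+t\,\n^2\tau(0).
\]
But $|\n^2\tau(0)|$ is a nonzero multiple of $m(m-1)r^{m-2}$, which is unbounded as $r\to0$. This contradicts the bound on $Z_\infty$.
\end{proof}

\end{document}
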